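\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Zx}{\mathbb{Z}_p^{\times}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Nulls}{\operatorname{Nulls}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\sgn}{\operatorname{sgn}}
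\newcommand{\Kum}{(\mathrm{Kum}_p)}
\newcommand{\Hec}{(\mathrm{Hec}_p)}

\begin{document}

\title{Orientations of Topological Modular Forms at Arbitrary Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the $E_\infty$-ring maps from $\mathrm{MU}$, $\mathrm{MSU}$, $\mathrm{MSpin}$, $\mathrm{MString}$ and their higher analogues to $tmf(\Gamma)$, for every subgroup $\Gamma\subset GL_2(\Z/N)$. Their characteristic series are exactly the $p$-adic averages of Eisenstein series of torsion points. We count the maps with a given series and determine when any map exists. The answer can depend on a cubic residue symbol, and $tmf(\Gamma)$ can be complex orientable without having an $E_\infty$ complex orientation.
\end{abstract}

\tableofcontents

\section*{Introduction}

A genus with values in a $\Q$-algebra is recorded by its characteristic series, which we write as
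\[
Q(u)=\exp\Big(\sum_k t_k\frac{u^k}{k!}\Big).
\]
For the genera that come from elliptic curves, the $t_k$ are Eisenstein series. Put $A_N=(\frac1N\Z/\Z)^2$, and let $E_k(a)$ be the Eisenstein series of weight $k$ attached to $a\in A_N$. Its definition is recalled in \S\ref{sec:eis}.

\begin{example}
The Witten genus has $t_k=E_k(0)$.
\end{example}

\begin{example}
Hirzebruch's genus of level $N$ \cite{Hir} has $t_k=E_k(0)-E_k(a)$, with $a$ of order $N$. The Ochanine genus has $t_k=(2^{1-k}-1)E_k(0)+2^{1-k}E_k(a)$, with $a$ of order $2$.
\end{example}

These genera all lift to maps of $E_\infty$-rings, and one would like a list of the genera that do. Ando, Hopkins and Rezk \cite{AHR} lifted the Witten genus to $\sigma:\mathrm{MString}\to tmf$. They characterized the series of all such maps by Kummer congruences and Hecke equations. Wilson \cite{Wil} extended this to the spectra $tmf(\Gamma)$ of Hill and Lawson \cite{HL}, working with $\Gamma_0(N)$ and $\Gamma_1(N)$. His main theorem treats $\mathrm{MString}$, treats $\mathrm{MSpin}$ when $N$ is even, and shows that the series determines the map up to a group of exponent at most two. He also constructed maps $\mathrm{MSpin}\to tmf[1/6]$. Absmeier \cite{Abs} gave a criterion of the same kind for $\mathrm{MU}\to Tmf_1(N)^\wedge_p$, and Senger \cite{Sen} proved that Hirzebruch's genus lifts uniquely to $\mathrm{MU}\to tmf_1(N)$.

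A criterion of this kind is an infinite system of congruences, and it does not say whether there is a solution. Naumann and Sprang \cite{NS} solved the system for $\mathrm{MString}$ at level one. As far as we know, it has not been solved at any other level. In this paper we remove the hypotheses on the level, allow all of the classical Thom spectra, and solve the system.

Fix a subgroup $\Gamma\subset GL_2(\Z/N)$ and a positive multiple $M$ of $N$. Call a prime \emph{good} if it does not divide $M$. Let $MG$ be one of
\[
\mathrm{MU}\langle 2n\rangle,\ n\ge1\ \text{ (the complex case)},\qquad
\mathrm{MO}\langle 2n\rangle,\ n\ge2\ \text{ (the real case)}.
\]
These include $\mathrm{MU}$, $\mathrm{MSU}$, $\mathrm{MSpin}$ and $\mathrm{MString}$.

\begin{theorem}\label{thm:main}
For $k\ge n$ let $t_k\in MF_k(\Gamma)\otimes\Q$ be a modular form of weight $k$. In the real case suppose that $t_k=0$ for $k$ odd.
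\begin{enumerate}
\item There is an $E_\infty$-ring map $MG\to tmf(\Gamma)[1/M]$ with characteristic series $\exp(\sum t_ku^k/k!)$ if and only if, for every good prime $p$, there are $\Z_p$-valued measures $\mu_a$ on $\Zx$, indexed by $a\in A_N$, such that $\mu_0$ has total mass $1$ and
\[
t_k=\sum_{a\in A_N}\Big(\int_{\Zx}x^k\,d\mu_a\Big)E_k(a)\qquad\text{for all }k\ge n.
\]
\item Such a map is unique up to homotopy, except in the real case when $M$ is odd and $-1\in\Gamma$. In that case there are exactly $2^{\aleph_0}$ homotopy classes with the given series.
\end{enumerate}
\end{theorem}

\begin{remark}
Our $t_k$ is the $2g_k$ of \cite{Wil}. At level one, Hopkins had indicated that the ambiguity in (2) is a large $\F_2$-vector space; see \cite{NS}.
\end{remark}

For $n\ge3$ the Witten genus always gives a map. For $n\le2$ the form $t_2$ must be modular, while $E_2(0)$ is not, and this leads to a condition at the primes $2$ and $3$. Let $p\in\{2,3\}$ be good and put $\Lambda_0=\Z_p[[1+2p\Z_p]]$, with Dirac measures $\delta_c$. For each prime $\ell\mid N$ let $\ell^*=\pm\ell$ lie in $1+2p\Z_p$. Define
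\[
\overline D=\Lambda_0[A_N]\Big/\Big(\sum_{\ell^*b=a}[b]-\delta_{\ell^*}[a]\ :\ \ell\mid N,\ a\in A_{N/\ell}\Big).
\]
This is a free $\Lambda_0$-module of finite rank. Since $\ell^2\equiv1\pmod p$, there is a homomorphism $\deg:\overline D\to\F_p$ sending $\sum\mu_a[a]$ to the total mass of $\sum_{a\ne0}\mu_a$. We say that $\Gamma$ is \emph{$p$-admissible} if $\deg$ is nonzero on the invariants $\overline D^{\,\Gamma}$.

\begin{theorem}\label{thm:exist}
Consider $E_\infty$-ring maps to $tmf(\Gamma)[1/M]$.
\begin{enumerate}
\item There is a map from $\mathrm{MU}$ if and only if there is one from $\mathrm{MSU}$, if and only if $\Gamma$ is $p$-admissible for each good $p\in\{2,3\}$. There is a map from $\mathrm{MSpin}$ if and only if, in addition, $M$ is even.
\item If there is a map from $MG$, then the characteristic series of all such maps form a torsor for a countably infinite product of copies of $\Z[1/M]$.
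\item If $\Gamma$ has an orbit on $A_N\setminus0$ of size prime to $p$, then $\Gamma$ is $p$-admissible. The converse holds if $N$ has at most two prime factors, or if $\Gamma$ is a product of subgroups of the factors $GL_2(\Z/\ell^s)$ of $GL_2(\Z/N)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:gamma0}
There is an $E_\infty$-ring map $\mathrm{MSpin}\to tmf_0(N)[1/2]$ if and only if $N$ has a prime factor that is not congruent to $1$ modulo $3$.
\end{corollary}

One might hope that the orbit condition in (3) is always necessary, or else that every complex orientable $tmf(\Gamma)$ has an $E_\infty$ complex orientation. Both statements are false.

\begin{theorem}\label{thm:cubic}
Let $\ell\equiv1\pmod3$ be prime. Let $\Gamma\subset GL_2(\Z/10\ell)$ be generated by an element $\gamma$ which is $\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$ modulo $10$ and a scalar of order $3$ modulo $\ell$. Then $tmf(\Gamma)$ is complex orientable. It receives an $E_\infty$-ring map from $\mathrm{MU}$, or from $\mathrm{MSpin}$, if and only if $10$ is not a cube modulo $\ell$.
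\end{theorem}

\begin{remark}
Here every nonzero orbit has size $3$. Maps exist for $\ell=7$ and do not exist for $\ell=37$. For general $\Gamma$ we do not reduce admissibility to a closed formula; the theorem shows that such a formula would have to involve residue symbols.
\end{remark}

The paper is organized as follows. In \S1 we fix notation and state the results we quote. In \S2 we follow the method of \cite{AHR,Wil} to describe the dotted arrows in
\[
\xymatrix{
g\ar[r]&gl_1S\ar[r]\ar[d]&gl_1S/g\ar@{-->}[dl]\\
&L_{K(1)\vee K(2)}gl_1tmf(\Gamma)^\wedge_p
}
\]
at every level. In \S3 we remove the localization. The obstruction in weight two is the one studied in \cite{Wil} under a torsion-freeness hypothesis, which we show always holds. The main new ingredient is in \S4, where we prove that an integral $p$-adic family of Eisenstein series comes from an integral element of a universal distribution. In \S5 we prove the theorems above.

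\section{Background on Orientations and Eisenstein Series}

\subsection{Orientations}

Let $K$ be $KU$ in the complex case and $KO$ in the real case. Put $bg=\tau_{\ge2n}K$ and $g=\Sigma^{-1}bg$. We write $v^k\in\pi_{2k}bg$ for a power of the Bott class, or for its realification.

For a spectrum $Z$ under $gl_1S$, let $\Nulls(g,Z)$ be the space of nullhomotopies of $g\to gl_1S\to Z$. If it is nonempty, it is a torsor for $\Map(bg,Z)$. By \cite{ABGHR}, $\Nulls(g,gl_1R)$ is the space of $E_\infty$-ring maps $MG\to R$.

A nullhomotopy gives a map $gl_1S/g\to Z$. The source is rationally $bg$, so the images of the $v^k$ are elements $\tau_k\in\pi_{2k}Z\otimes\Q$, which we call the \emph{classes} of the nullhomotopy. For $Z=gl_1R$ they are the coefficients $t_k$ of the characteristic series \cite[\S3]{AHR}, once signs are suitably normalized. Theorem \ref{thm:main} is insensitive to replacing $u$ by $-u$.

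\subsection{Level structures}\label{sec:level}

Consider elliptic curves $E$ over $\Z[1/M]$ with a $\Gamma$-orbit of isomorphisms $\alpha:A_N\to E[N]$. Let $\mathscr M_\Gamma$ be the normalization of the compactified moduli stack of elliptic curves in the stack of these objects. It is smooth and proper. Put $MF_k(\Gamma)=H^0(\mathscr M_\Gamma,\omega^k)$, and write $MF_k(N)$ when $\Gamma$ is trivial.

Let $R=Tmf(\Gamma)[1/M]$ be the global sections of the sheaf of \cite{HL}. Since $MG$ is connective, we may use $R$ in place of its connective cover $tmf(\Gamma)[1/M]$. Each $\pi_jR$ is finitely generated over $\Z[1/M]$. For $k\ge1$,
\begin{equation}\label{eq:rational}
\pi_{2k}R\otimes\Q=MF_k(\Gamma)\otimes\Q,\qquad
\pi_{2k+1}R\otimes\Q=H^1(\omega^{k+1})\otimes\Q=0.
\end{equation}

Put $e(b)=\exp(2\pi ib)$ and $\cO=\Z[\zeta_N]$, and let $\sigma_c$ be the automorphism $\zeta_N\mapsto\zeta_N^c$. We take $q$-expansions at the Tate curve with level structure $(a_1,a_2)\mapsto q^{a_1}e(a_2)$. It meets every geometric component of every fiber of $\mathscr M_\Gamma$.

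Fix a good prime $p$. Put $\cA=(\Z_p\otimes\cO)[[q^{1/N}]]$, with the Frobenius lift $\varphi$ given by $\sigma_p$ and $q^{1/N}\mapsto q^{p/N}$. For a series $f$ of weight $k$ put
\[
f^{(p)}=(1-p^{k-1}\varphi)f.
\]
This operation is injective for $k\ge2$, and for $k=1$ its kernel consists of constants. So it is injective on modular forms of positive weight. We use the operators
\[
\langle p\rangle f(E,\alpha)=f(E,p\alpha),\qquad
T_pf(E,\alpha)=\frac1p\sum_{\pi:E\to E/C}\pi^*f(E/C,\pi\alpha),
\]
where $C$ runs over the subgroups of order $p$, and we put $\mathcal H_p=1-T_p+p^{k-1}\langle p\rangle$.

Write $R_p=R^\wedge_p$, $R_1=L_{K(1)}R$, $R_2=L_{K(2)}R$ and $R_{12}=L_{K(1)}R_2$. Write $K^\vee_*Z=\pi_*L_{K(1)}(KU\wedge Z)$. Call $p$ \emph{exceptional} if $p=2$ and $-1\in\Gamma$. We use three standard facts. The first two come from the construction of the sheaf \cite{Beh,HL}, together with the fact that global sections commute with smash products \cite{MM}; see also \cite[\S2]{Wil}.

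\begin{enumerate}
\item[(A)] The spectrum $R_2$ is a product, over the supersingular points, of homotopy fixed points of Morava $E$-theories for their automorphism groups. Every component of $\mathscr M_\Gamma\otimes\F_p$ contains such a point. The maps $\pi_{2k}R_p\to\pi_{2k}R_2\to\pi_{2k}R_{12}$ are rationally injective for $k\ge1$.

\item[(B)] For $Y=R_1$ or $R_{12}$ we have $K^\vee_*Y=V_Y[v^{\pm1}]$. Here $V_Y$ is the torsion-free $p$-complete ring of functions on the Igusa tower over the ordinary locus, respectively over the punctured supersingular discs. The group $\Zx$ acts freely on this tower unless $p$ is exceptional. In that case $-1$ acts trivially and $1+4\Z_2$ acts freely. The $q$-expansion map $V_{R_1}\to\cA$ is injective modulo $p$ \cite{Katz}.

\item[(C)] There are equivalences $\log_i:L_{K(i)}gl_1R_p\to R_i$ for $i=1,2$. On $\pi_{2k}R_p\otimes\Q$, $k\ge1$, they are given by $\log_1f=f^{(p)}$ and $\log_2f=\mathcal H_pf$. These are Rezk's formulae \cite{Rez}, with the power operations expressed by isogenies. The diamond operator comes from the subgroup $E[p]$; compare \cite{Abs}.
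\end{enumerate}

\subsection{Eisenstein series and measures}\label{sec:eis}

For $a=(a_1,a_2)\in A_N$ and $k\ge1$ put
\[
E_k(a)=c_k(a)+\sum_{m\ge1}m^{k-1}\Big(\sum_{0<h\equiv a_1}e(ma_2)q^{hm}+(-1)^k\sum_{0<h\equiv-a_1}e(-ma_2)q^{hm}\Big),
\]
with congruences taken modulo $\Z$. The constant terms are as follows.
\begin{itemize}
\item If $a=0$, then $c_1=0$ and $c_k=\zeta(1-k)$ for $k\ge2$.
\item If $a_1=0\ne a_2$, then $c_k=\mathrm{Li}_{1-k}(e(a_2))$, with $\frac12$ added when $k=1$.
\item If $0<a_1<1$, then $c_1=\frac12-a_1$ and $c_k=0$ for $k\ge2$.
\end{itemize}
We recall some classical properties \cite[\S3]{Kato}. For $k\ne2$ these series lie in $MF_k(N)\otimes\Q$. A linear combination of the $E_2(a)$ is modular if and only if its coefficients sum to zero. The group $GL_2(\Z/N)$ acts on these forms through its action on $A_N$, and
\begin{equation}\label{eq:dist}
E_k(-a)=(-1)^kE_k(a),\qquad\sum_{\ell b=a}E_k(b)=\ell^kE_k(a).
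\end{equation}

\begin{lemma}\label{lem:hecke}
For $k\ge3$, the common kernel of the $\mathcal H_p$ on $MF_k(N)\otimes\Q$, as $p$ runs over the good primes, is the $\Q$-span of the $E_k(a)$.
\end{lemma}

\begin{proof}
The space is the direct sum of the cusp forms and the $\Q(\zeta_N)$-span of the $E_k(a)$ \cite[Ch.~4]{DS}. Both summands are stable under $\mathcal H_p$. For $p\equiv1\pmod N$, the norm of $T_p$ on cusp forms, for the invariant supremum norm, is at most $(p+1)p^{k/2-1}<1+p^{k-1}$. So the kernel contains no nonzero cusp form.

Up to a constant, $E_k(a)$ is the lattice sum $\sum_{w\in L}(z+w)^{-k}$ at a torsion point $z$. Summing over the lattices that contain $L$ with index $p$ gives $T_pE_k(a)=E_k(a)+p^{k-1}E_k(pa)$. By the Weil pairing, $T_p$ is $\sigma_p$-semilinear and $\langle p\rangle$ is $\sigma_p^2$-semilinear. So on the second summand $\mathcal H_p$ is induced by the operator
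\[
(1-p^{k-1}\sigma_p\otimes p_*)(1-\sigma_p\otimes1)\quad\text{on }\ \Q(\zeta_N)\otimes\Q[A_N].
\]
These operators commute and are semisimple, so their common kernel surjects onto the common kernel in any quotient. The first factor is invertible, and the $\sigma_p$ exhaust the Galois group. So the common kernel is $\Q[A_N]$.
\end{proof}

Let $\Lambda=\Z_p[[\Zx]]$ be the ring of measures on $\Zx$. The $k$th moment of a measure is the integral of $x^k$. For any $k_0$, the integer-valued polynomials divisible by $x^{k_0}$ are dense in $C(\Zx,\Z_p)$. Hence a measure with values in a torsion-free $p$-complete group is determined by its moments of order at least $k_0$. We use this repeatedly.

For $\mu=\sum\mu_a[a]\in\Lambda[A_N]$ put
\[
E_k(\mu)=\sum_a\Big(\int x^kd\mu_a\Big)E_k(a).
\]
Let $\iota$ be the $\Lambda$-linear involution $[a]\mapsto\delta_{-1}[-a]$, so that $E_k(\iota\mu)=E_k(\mu)$. We regard elements $\phi$ of a group ring of $A_N$ as functions on $(\Q/\Z)^2$ that vanish off $A_N$, and we put $\tilde\phi(h,m)=\sum_b\phi(h,b)e(mb)$. For $r\in\frac1N\Z_{>0}$ define
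\[
\cS\mu(r)=\sum_{m\ge1,\ p\nmid m}m^{-1}\delta_m\,\tilde\mu(r/m,m)\in\Lambda\otimes\cO.
\]

\begin{lemma}\label{lem:measure}
For $k\ge1$, the coefficient of $q^r$ in $E_k(\mu)^{(p)}$ is the $k$th moment of $\cS(\mu+\iota\mu)(r)$. The series $E_k(\mu)^{(p)}$, $k\ge1$, are the moments of an $\cA$-valued measure if and only if $\mu_0$ has total mass zero. The same criterion holds if only $k\ge k_0$ is considered.
\end{lemma}

\begin{proof}
The operator $1-p^{k-1}\varphi$ removes the terms with $p\mid m$, which gives the first claim. It remains to consider the constant terms of the $E_k(a)^{(p)}$. They vanish if $a_1\ne0$. If $a_1=0\ne a_2$, they are the integrals of $x^{k-1}$ over $\Zx$ against the measure with Amice transform $e(a_2)T/(1-e(a_2)T)$. This measure is integral because $1-e(a_2)$ is a unit. If $a=0$, they are the moments $(1-p^{k-1})\zeta(1-k)$ of the Kubota--Leopoldt pseudo-measure. Its product with $\mu_0$ is a measure if and only if $\mu_0$ has total mass zero.
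\end{proof}

\begin{definition}
We consider two conditions on a sequence of modular forms $(t_k)_{k\ge n}$.
\begin{itemize}
\item[] $\Kum$: the series $(t_k-E_k(0))^{(p)}$, $k\ge n$, are moments of an $\cA$-valued measure on $\Zx$.
\item[] $\Hec$: $\mathcal H_pt_k=0$ for all $k\ge\max(n,3)$.
\end{itemize}
\end{definition}

\section{The $K(1)\vee K(2)$-local Case}

Fix a good prime $p$ and put $X=L_{K(1)\vee K(2)}gl_1R_p$. In this section and the next, $t_k\in MF_k(\Gamma)\otimes\Q_p$ for $k\ge n$, and $t_k=0$ for odd $k$ in the real case.

\begin{theorem}\label{thm:local}
There is a point of $\Nulls(g,X)$ with classes $t_k$ if and only if $\Kum$ and $\Hec$ hold. Such points form a single component, except in the real case with $p$ exceptional, when they form $2^{\aleph_0}$ components.
\end{theorem}

\subsection{Maps out of $K$-theory}

We need the following version of the computations in \cite[\S2.2]{Wil}.

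\begin{lemma}\label{lem:maps}
Let $Y$ be $R_1$ or $R_{12}$. Let $Z$ be a spectrum with $K(1)_*Z$ countable and concentrated in even degrees.
\begin{enumerate}
\item If $p$ is not exceptional, or if $Z=KU$, then $[\Sigma Z,Y]=0$ and $[Z,Y]=\Hom_{\Zx}(K_0^\vee Z,V_Y)$.
\item If $p$ is exceptional and $Z$ is $S$ or $KO$, then $[\Sigma^jZ,Y]=\Hom_{\Z_2^\times}(K_0^\vee Z,V_Y\otimes\pi_jKO)$. The restriction $[\Sigma KO,Y]\to\pi_1Y$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ generate $1+2p\Z_p$, and let $\Delta\subset\Zx$ be the torsion subgroup. Let $L$ be a finite continuous $\F_p$-representation of $1+2p\Z_p$. By (B) and Galois descent, $c-1$ is onto on $\Hom(L,V_Y/p)$, and its kernel is an exact functor of $L$. The module $K_0^\vee Z$ is pro-free, and its reduction is the union of a sequence of such $L$. By the Mittag-Leffler condition and completeness, $c-1$ is onto on $\Hom(K_0^\vee Z,V_Y/p)$ and on $\Hom(K_0^\vee Z,V_Y)$. The same holds after twisting by a character.

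(1) The homotopy of $F(Z,L_{K(1)}(KU\wedge Y))$ is $\Hom(K_0^\vee Z,V_Y)[v^{\pm1}]$. We recover $F(Z,Y)$ by taking the fiber of $\psi^c-1$ and then $\Delta$-homotopy fixed points. So it suffices to show that the $c$-invariants have no higher $\Delta$-cohomology. For $p$ odd this is clear. For $p=2$ and $-1\notin\Gamma$, they form a semilinear module over the $\Delta$-Galois extension $V_Y^c$. For $Z=KU$ they form an induced module, since $K_0^\vee KU=C(\Zx,\Z_p)$.

(2) The $\Delta$-homotopy fixed point spectral sequence for $L_{K(1)}(KO\wedge Y)$ has $E_2$-term $V_Y\otimes E_2(KO)$. Its $d_3$ restricts to a derivation $V_Y\to V_Y/2$. The derivation kills the inverse of the $j$-invariant, which lies in $\pi_0L_{K(1)}tmf$ \cite{Lau}. The ring $V_Y/2$ is ind-\'etale over its ring of invariants $B_Y$. For $Y=R_1$, the ring $B_Y$ is that of a smooth affine curve which is generically separable over $\F_2[j^{-1}]$. For $Y=R_{12}$, it is a finite product of finite separable extensions of $\F_2((j))$, a field generated by $j$ and its subfield of squares. In either case the derivation vanishes.

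Hence $\pi_*L_{K(1)}(KO\wedge Y)=V_Y\otimes\pi_*KO$. For our two choices of $Z$, the completed $KO$-homology is pro-free on $K_0^\vee Z$. Taking the fiber of $\psi^c-1$ gives the formula. The last claim follows from exactness in $L$, since the unit $\F_2\to K_0^\vee KO/2$ is injective.
\end{proof}

In particular, $\pi_*Y\otimes\Q$ is concentrated in even degrees, and $\pi_{2k}R_1\otimes\Q$ is detected by $q$-expansions. Also $[KU,Y]$ is the group of equivariant $V_Y$-valued measures on $\Zx$. The $k$th moment of such a measure is the image of $v^k$ \cite[\S9]{AHR}. Realification identifies $K_0^\vee KO$ with the $\{\pm1\}$-coinvariants of $C(\Zx,\Z_p)$, so $[KO,Y]$ is the subgroup of measures invariant under $x\mapsto-x$.

\subsection{Gluing}

By (C), $X$ is the pullback of the localization $R_2\to R_{12}$ along a map $\lambda:R_1\to R_{12}$ with $\lambda\log_1=\log_2$. By (A) and Lemma \ref{lem:maps}, $\pi_{2k}X\otimes\Q$ injects into $\pi_{2k}R_1\otimes\Q$ for $k\ge1$. So it is detected by $q$-expansions, and $MF_k(\Gamma)\otimes\Q_p$ injects into it. The spectrum $bg$ is $K(2)$-acyclic and $K(1)$-equivalent to $K$, so there is an exact sequence
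\begin{equation}\label{eq:MV}
[\Sigma K,R_1]\to[\Sigma K,R_{12}]\to[bg,X]\to[K,R_1]\xrightarrow{\lambda}[K,R_{12}].
\end{equation}

Bounded above spectra are $K(1)\vee K(2)$-acyclic, so $\Nulls(g,X)$ is unchanged on passing to a connective cover of $g$. Thus the string orientation gives a point $\sigma\in\Nulls(g,X)$ for every $G$.

\begin{lemma}\label{lem:base}
The $q$-expansion of $\log_1\tau_k(\sigma)$ is $E_k(0)^{(p)}$ for all $k\ge n$.
\end{lemma}

\begin{proof}
For $k\ge3$ this is the theorem of \cite{AHR}. For the rest we may take $bg=bu$ and work at level one. Map to $KU[[q]]$ \cite{HL}, and compare $\sigma$ with the $E_\infty$ Todd orientation \cite{Joa}. Applying $\log_1$ to the classes of the latter gives the constant terms of the $E_k(0)^{(p)}$. The difference of the two nullhomotopies is a map $KU\to KU^\wedge_p[[q]]$, that is, a measure. For $k\ge3$ its moments are the nonconstant parts of the $E_k(0)^{(p)}$. By Lemma \ref{lem:measure}, these nonconstant parts are the moments of a measure for all $k\ge1$. The two measures agree.
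\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Use $\sigma$ to identify $\pi_0\Nulls(g,X)$ with $[bg,X]$. Suppose a point has classes $t_k$. Its image in $[K,R_1]$ is a measure with moments $(t_k-E_k(0))^{(p)}$, so $\Kum$ holds. Its image in $[bg,R_2]=0$ vanishes, so $\mathcal H_p(t_k-E_k(0))=0$ for $k\ge\max(n,3)$. With Lemma \ref{lem:hecke} this gives $\Hec$.

Conversely, take the measure given by $\Kum$. Its moments of order $k\ge\max(n,3)$ are forms of weight $k$ in $V_{R_1}[1/p]$. By (B), $V_{R_1}$ is closed and saturated in $\cA$. So the measure takes values in $V_{R_1}$ and is equivariant. In the real case its odd moments vanish, so it is even. It therefore defines a map $f:K\to R_1$. The moments of $\lambda f$ of large order vanish by $\Hec$, so $\lambda f=0$. By \eqref{eq:MV}, $f$ lifts to $[bg,X]$, and by Lemma \ref{lem:base} any lift has classes $t_k$.

The classes determine $f$, and the lifts form a torsor for the cokernel of $[\Sigma K,R_1]\to[\Sigma K,R_{12}]$. By Lemma \ref{lem:maps}, this cokernel vanishes unless $K=KO$ and $p$ is exceptional. In that case it has cardinality at most $2^{\aleph_0}$, and it surjects onto the cokernel of $\pi_1R_1\to\pi_1R_{12}$. Now $\pi_1R_1=B_{R_1}$ is countable, while $\pi_1R_{12}=B_{R_{12}}$ contains $\F_2((j))$. So the cardinality is exactly $2^{\aleph_0}$.
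\end{proof}

\section{Passing to $p$-complete Orientations}

\begin{theorem}\label{thm:complete}
Suppose that $\beta\in\Nulls(g,X)$ has classes $t_k\in MF_k(\Gamma)\otimes\Q_p$. If $n=1$, suppose also that $t_1+\frac12\in\cA$. Then exactly one component of $\Nulls(g,gl_1R_p)$ maps to the component of $\beta$.
\end{theorem}

\subsection{The discrepancy spectrum}

Let $F$ be the fiber of $gl_1R_p\to X$.

\begin{lemma}\label{lem:F}
The group $\pi_jF$ vanishes for $j\ge4$, and $\pi_3F$ is torsion-free.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.11]{AHR}, the fiber of $gl_1R_p\to L_2gl_1R_p$ has no homotopy above degree $2$. It agrees with $F$ modulo $p$, so $\pi_j(F/p)=0$ for $j\ge4$. Hence $\pi_jF$ is $p$-divisible for $j\ge4$ and has no $p$-torsion for $j\ge3$. These groups are Ext-$p$-complete, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete} for $n\ge2$]
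The nullhomotopy $\beta$ lifts the map $g\to gl_1R_p$ to a map $o(\beta):g\to F$. The lifts of $\beta$ are the nullhomotopies of $o(\beta)$. If $n\ge3$, then $\Map(g,F)$ is contractible. If $n=2$, it is the discrete torsion-free group $\Hom(\pi_3g,\pi_3F)$. Rationally, $o(\beta)$ is the image of $\tau_2(\beta)$ under the boundary map $\pi_4X\to\pi_3F$. This image vanishes, because $\tau_2(\beta)=t_2$ comes from $\pi_4R_p\otimes\Q$. So $o(\beta)=0$, and the space of lifts is contractible.
\end{proof}

\subsection{Complex orientations}

Now let $n=1$. As in \cite{Abs,Sen}, we compare $bu$ with projective space. Put $g_0=\Sigma^{-1}\Sigma^\infty\CP^2$. A component of $\Nulls(g_0,gl_1R_p)$ is a Thom class for the tautological bundle over $\CP^2$.

\begin{lemma}\label{lem:thom}
Under the hypotheses of Theorem \ref{thm:complete}, no geometric point of $\mathscr M_\Gamma\otimes\F_p$ has an automorphism of order $p$. There is exactly one Thom class over $\CP^2$ whose classes are $t_1$ and $t_2$.
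\end{lemma}

\begin{proof}
Let $I$ be the ideal of the identity in the universal formal group. The expression $u/Q(u)$ modulo $u^4$ defines a splitting of $I/I^4\to I/I^2=\omega$ over $\mathscr M_\Gamma\otimes\Q_p$. We claim that it is integral. Since $\mathscr M_\Gamma$ is smooth, this can be checked on the Tate curve, where $y=e^u-1$ is an integral coordinate. Put $s_1=t_1+\frac12$ and $s_2=t_2+\frac1{12}$. Then
\[
\frac{y\,Q(u)}{u}=1+s_1y+\frac{s_1^2-s_1+s_2}{2}\,y^2+\cdots.
\]
By $\Kum$ and Lemma \ref{lem:measure}, $s_1^{(p)}$ and $s_2^{(p)}$ are the first two moments of an $\cA$-valued measure. So $s_2\in\cA$, and $s_1\in\cA$ by hypothesis. If $p=2$ the two moments are congruent, so $s_2\equiv s_1-\varphi s_1\equiv s_1-s_1^2\pmod2$. This proves the claim.

An automorphism $\alpha$ of order $p$ in characteristic $p$ acts trivially on $\omega$. Because of the splitting, it acts trivially on the formal group modulo $I^4$. So the endomorphism $\alpha-1$ vanishes to order at least $4$. Such an $\alpha$ can exist only for $p\le3$. For $p=3$, the map $\alpha-1$ is an isogeny of degree $3$, a contradiction. For $p=2$ we have $\alpha=-1$, so $-1\in\Gamma$. Then $-1$ is also an automorphism of an ordinary point, where $[-2]$ vanishes to order $2$. This is again a contradiction.

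Thus $\mathscr M_\Gamma\otimes\Z_p$ is tame and has no coherent cohomology above degree $1$. The descent spectral sequence gives $\widetilde R_p^2(\CP^3)=H^0(\omega^{-1}\otimes I/I^4)$. So Thom classes over $\CP^2$ are the same as splittings, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete} for $n=1$]
The map $\Sigma^\infty\CP^2\to bu$ is an isomorphism on $\pi_j$ for $j\le4$, and $\pi_5bu=0$. So the cofiber of $g_0\to g$ is $5$-connective. By Lemma \ref{lem:F}, $\Map(g,F)\simeq\Map(g_0,F)$, and we get a homotopy pullback square
\[
\xymatrix{
\Nulls(g,gl_1R_p)\ar[r]\ar[d]&\Nulls(g,X)\ar[d]\\
\Nulls(g_0,gl_1R_p)\ar[r]&\Nulls(g_0,X).
}
\]
By Lemma \ref{lem:thom}, $p$ is not exceptional. By (A) and Lemma \ref{lem:maps}, the homotopy groups of $R_1$, $R_2$ and $R_{12}$ are then even and torsion-free. It follows that $[\CP^2,X]$ is torsion-free. So a component of $\Nulls(g_0,X)$ is determined by $\tau_1$ and $\tau_2$, and exactly one Thom class is compatible with $\beta$.

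It remains to show that the right vertical map is onto on $\pi_1$. By evenness, $[\Sigma\CP^2,X]$ is a quotient of $[\Sigma^2\CP^2,R_{12}]$. So it suffices to show that $[\Sigma^2bu,R_{12}]\to[\Sigma^2\CP^2,R_{12}]$ is onto. A basis of $\widetilde K_0\CP^2$ maps to the functions $x$ and $\binom x2$ in $C(\Zx,\Z_p)$. These are independent modulo $p$, as one sees at $x=\pm1$. So the cofiber of $\Sigma^\infty\CP^2\to bu$ has even $K(1)$-homology, and Lemma \ref{lem:maps}(1) applies to it.
\end{proof}

\section{Solving the Kummer Congruences}

The aim of this section is the following statement, which involves no topology.

\begin{theorem}\label{thm:solve}
Suppose that $t_k\in MF_k(N)\otimes\Q$, $k\ge n$, satisfy $\Kum$ and $\Hec$ for all good primes. Then for each good $p$ there is $\mu\in\Lambda[A_N]$ such that $\mu_0$ has total mass $1$ and $t_k=E_k(\mu)$ for all $k\ge n$.
\end{theorem}

Lemma \ref{lem:hecke} provides coefficients one weight at a time. They are not unique, because of the relations \eqref{eq:dist}, and the problem is to choose them in an integral family.

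\subsection{The universal distribution}

Put $\cT=\Z_p[z_\ell^{\pm1}:\ell\mid N]$. We make $\Lambda$ a $\cT$-algebra by $z_\ell\mapsto\delta_\ell$. For a $\cT$-module $B$, define commuting operators $\partial_\ell:B[A_d]\to B[A_{d\ell}]$ by
\[
\partial_\ell[a]=\sum_{\ell b=a}[b]-z_\ell[a].
\]
Form the Koszul complex
\[
C_j=\bigoplus_{\ell_1<\dots<\ell_j}B[A_{N/\ell_1\cdots\ell_j}]\,\varepsilon_{\ell_1}\wedge\dots\wedge\varepsilon_{\ell_j},
\]
where the $\ell_i$ are primes dividing $N$ and $d(w\varepsilon_\ell)=\partial_\ell w$. Put $D(B)=H_0(C_\bullet)$ and $D=D(\Lambda)$. By \eqref{eq:dist}, $E_k(\mu)$ depends only on the class of $\mu$ in $D/(1-\iota)$. The next lemma is a twisted form of results of Kubert and Anderson \cite{Kub,And}.

\begin{lemma}\label{lem:koszul}
The complex $C_\bullet$ is a resolution of $D(B)$. The module $D(B)$ has a finite $GL_2(\Z/N)$-stable filtration with graded pieces
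\[
B\otimes\bigotimes_{\ell^j\|d}J_{\ell^j},\qquad d\mid N.
\]
Here $J_{\ell^j}$ is the torsion-free cokernel of the pullback map $\Z[P_{\ell^{j-1}}]\to\Z[P_{\ell^j}]$, and $P_d$ is the set of vectors of order $d$ in $(\Z/d)^2$. In particular $D$ is free over $\Lambda$, and $1+\iota$ maps $D/(1-\iota)$ isomorphically onto the $\iota$-invariants of $D$.
\end{lemma}

\begin{proof}
Filter $C_\bullet$ by giving $[a]\varepsilon_{\ell_1}\wedge\dots\wedge\varepsilon_{\ell_j}$ the weight $\ell_1\cdots\ell_j\operatorname{ord}(a)$. In the associated graded, $\partial_\ell[a]$ is the sum of the $[b]$ with $\ell b=a$ and $\operatorname{ord}b=\ell\operatorname{ord}a$. Identify the points of order $d$ with $P_d$ by multiplying by $d$. The piece of weight $d$ becomes the tensor product of $B$ with the split injections $\Z[P_{\ell^{j-1}}]\to\Z[P_{\ell^j}]$ for $\ell^j\|d$. This proves the first two claims.

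The ring $\Lambda$ is an induced module for $\{\pm1\}$. So each graded piece of $D$ is induced for $\iota$, and the Tate cohomology of $\iota$ on $D$ vanishes.
\end{proof}

\subsection{Recovering a distribution from its $q$-expansion}

\begin{proposition}\label{prop:retract}
The map $\cS$ factors through $D$. The resulting map $D\to\prod_r\Lambda\otimes\cO$ has a $\Lambda$-linear left inverse $\Pi$ that depends on only finitely many coordinates.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the primes that do not divide $N$.} For $\phi\in B[A_N]$ put
\[
W\phi(r)=\sum_m m^{-1}z(m)\,\tilde\phi(r/m,m).
\]
Here $m$ runs over the products of powers of primes dividing $N$, and $z(m)=\prod z_\ell^{v_\ell(m)}$. A direct calculation gives
\begin{equation}\label{eq:fourier}
\widetilde{\partial_\ell w}(h,m)=\ell\,\tilde w(\ell h,m/\ell)-z_\ell\,\tilde w(h,m),
\end{equation}
where the first term is omitted if $\ell\nmid m$. So the sum for $W\partial_\ell w$ telescopes to zero. For $B=\Lambda$ we have
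\[
\cS\mu(r)=\sum_{(c,Np)=1}c^{-1}\delta_c\,\sigma_c\big(W\mu(r/c)\big).
\]
By M\"obius inversion, each $W\mu(r)$ is a $\Lambda$-linear function of finitely many values of $\cS\mu$. It therefore suffices to show that finitely many coordinates of $W$ give a split injection out of $D(\cT)$.

\emph{Step 2: prime powers.} Let $N=\ell^s$, and write $z=z_\ell$ and $\xi=z/\ell$. We show that $W$ is injective on $D(B)$ for every $\cT$-module $B$. Suppose $W\phi=0$. For $h\in\frac1N\Z_{>0}$ and $j\ge0$, the equation $W\phi(\ell^jh)=0$ lets us define
\[
H(h,j)=-z^{-1}\sum_{0\le i\le j}\xi^{i-j}\tilde\phi(\ell^{j-i}h,\ell^i)
=z^{-1}\sum_{i>j}\xi^{i-j}\tilde\phi(\ell^{j-i}h,\ell^i).
\]
The first expression shows that $H(h,j)$ depends only on $h$ modulo $\Z$. The second shows that it vanishes unless $h\in\frac\ell N\Z$, that it lies in $B\otimes\Z[\zeta_{N/\ell}^{\ell^j}]$, and that it is independent of $j$ for $j\ge s-1$.

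After inverting $\ell$, the group ring of a cyclic group of order $N/\ell$ is the product of the rings $\Z[1/\ell][\zeta_{N/\ell}^{\ell^j}]$ for $0\le j\le s-1$. So there is $w\in B[A_{N/\ell}]$ with $\tilde w(h,\ell^j)=H(h,j)$ for all $h$ and $j$. By \eqref{eq:fourier} and the first expression, $\widetilde{\partial_\ell w}(h,\ell^j)=\tilde\phi(h,\ell^j)$. Hence $\phi=\partial_\ell w$, as required.

Taking $B$ to be the residue fields of $\cT$, we see that the coordinates of $W$ generate the dual of the finite free module $D(\cT)$. So finitely many of them do.

Now $W\phi(r)$ depends only on the $\ell$-adic valuation of $r$ and on its unit part modulo $\ell^s$. Let $X_\ell$ be the module of $\Z_p\otimes\Z[\zeta_{\ell^s}]$-valued functions of these two data, with the valuation bounded by a large constant. Writing $\cT_\ell=\Z_p[z_\ell^{\pm1}]$, we have an exact sequence
\begin{equation}\label{eq:localseq}
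\cT_\ell[A_{\ell^{s-1}}]\xrightarrow{\ \partial_\ell\ }\cT_\ell[A_{\ell^s}]\xrightarrow{\ W\ }\cT_\ell\otimes X_\ell
\end{equation}
in which $W$ has projective cokernel. It is equivariant for the scalars $(\Z/\ell^s)^\times$, acting on $X_\ell$ by $(cf)(r)=\sigma_cf(r/c)$.

\emph{Step 3: general $N$.} Tensoring the sequences \eqref{eq:localseq} over $\Z_p$ gives an exact sequence of $\cT$-modules
\begin{equation}\label{eq:globalseq}
C_1\longrightarrow C_0\longrightarrow\cT\otimes\bigotimes_\ell X_\ell
\end{equation}
in which the last map has projective cokernel. By the Chinese remainder theorem, the coordinates on the right are indexed by finitely many $r\in\frac1N\Z_{>0}$.

The maps in \eqref{eq:globalseq} differ from the ones we want by a twist. Let $\rho_\ell$ be the scalar which is $1$ on the $\ell$-primary factor and $\ell$ on all the other factors. By the definitions, substituting $z_\ell\rho_\ell$ for each $z_\ell$ turns the two maps into $(\partial_\ell\rho_\ell)_\ell$ and $W$. This substitution is conjugation by the automorphism
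\[
\Big(\prod z_\ell^{i_\ell}\Big)\otimes x\longmapsto\Big(\prod z_\ell^{i_\ell}\Big)\otimes\Big(\prod\rho_\ell^{i_\ell}\Big)x .
\]
That automorphism is linear over $\cT'=\Z_p[z_\ell^{\pm\kappa}]$, where $\kappa$ is the order of $(\Z/N)^\times$.

It follows that $W:D(\cT)\to\cT\otimes\bigotimes X_\ell$ is injective, and that its cokernel is projective over $\cT'$. The ring $\cT$ is regular and is finite free over the regular ring $\cT'$. So the cokernel is a maximal Cohen--Macaulay $\cT$-module, and it is projective by the Auslander--Buchsbaum formula. Hence $W$ splits.
\end{proof}

\begin{corollary}\label{cor:inj}
If $E_k(\mu)=0$ for all large $k$, then $\mu=0$ in $D/(1-\iota)$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:measure}, $\cS(\mu+\iota\mu)=0$. Apply Proposition \ref{prop:retract} and Lemma \ref{lem:koszul}.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Theorem \ref{thm:solve}]
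Put $k_0=\max(n,3)$. By Lemma \ref{lem:hecke}, for $k\ge k_0$ we can write $t_k=\sum\phi_k(a)E_k(a)$ with $\phi_k\in\Q[A_N]$. By $\Kum$ and Lemma \ref{lem:measure}, there is $\nu\in\prod_r\Lambda\otimes\cO$ whose $k$th moment is the list of nonconstant coefficients of $t_k^{(p)}$. Put $\psi=\Pi\nu\in D$.

Extend scalars along the $k$th moment map $\Lambda\to\Q_p$. Then $\nu$ becomes $\cS(\phi_k+\iota\phi_k)$, so $\psi$ becomes $\phi_k+\iota\phi_k$. Since $D$ is free, its elements are determined by these specializations, and so $\iota\psi=\psi$. By Lemma \ref{lem:koszul}, $\psi$ is the class of $\mu+\iota\mu$ for some $\mu\in\Lambda[A_N]$. Then $2E_k(\mu)=E_k(\psi)=2t_k$ for $k\ge k_0$.

Now $\Kum$ and Lemma \ref{lem:measure}, applied to $\mu-[0]$, show that $\mu_0$ has total mass $1$. They also show that $(t_k-E_k(\mu))^{(p)}$, $k\ge n$, are the moments of a measure. This measure is zero, since its moments of order at least $k_0$ vanish. So $t_k=E_k(\mu)$ in the remaining weights too. In weight one we use that both sides are modular.
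\end{proof}

\section{Constructing Orientations}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a map, Theorem \ref{thm:local} shows that $\Kum$ and $\Hec$ hold at every good prime. Theorem \ref{thm:solve} then provides the measures.

Conversely, suppose that the measures exist. Then $\Kum$ holds by Lemma \ref{lem:measure}, and $\Hec$ holds by Lemma \ref{lem:hecke}. For $n=1$ we must also check that $t_1+\frac12\in\cA$. We have $E_1(0)=0$, and $E_1(a)-\frac12\in\cA$ for $a\ne0$. So
\[
t_1\equiv\frac12\sum_{a\ne0}\int x\,d\mu_a\pmod{\cA},
\]
and there is nothing more to prove for $p$ odd. For $p=2$, all moments of a measure are congruent modulo $2$. We have $\sum_a\int x^2d\mu_a=0$, because $t_2$ is modular. Since $\mu_0$ has mass $1$, the displayed sum is odd, as required.

Theorems \ref{thm:local} and \ref{thm:complete} now give maps $MG\to R_p$ with the given series, and count them. To assemble these, map $MG$ into the arithmetic square
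\[
\xymatrix{
R\ar[r]\ar[d]&\prod_pR_p\ar[d]\\
R_\Q\ar[r]&(\prod_pR_p)_\Q .
}
\]
By \eqref{eq:rational} and finite generation, the space of maps to the lower right corner has simply connected components. These components are detected by the classes in the groups $\pi_{2k}R_p\otimes\Q$. So the set of homotopy classes of maps to $R$ with a given rational series is the product of the corresponding sets for the $R_p$. This proves both parts.
\end{proof}

\subsection{Existence}

Let $\cP_p\subset D/(1-\iota)$ be the set of $\Gamma$-invariant classes $\mu$ such that
\begin{itemize}
\item $\mu_0$ has total mass $1$;
\item $\sum_a\int x^2d\mu_a=0$, if $n\le2$;
\item $\mu$ is fixed by $a\mapsto-a$, in the real case.
\end{itemize}
The first two conditions are unaffected by the relations that define $D/(1-\iota)$. The set $\cP_p$ is compact, and it is either empty or a coset of a $\Z_p$-submodule. By Theorem \ref{thm:main} and Corollary \ref{cor:inj}, the characteristic series of maps $MG\to R$ are the sequences of rational modular forms that come from $\cP_p$ for every good $p$.

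The following patching argument is modeled on that of \cite{NS} at level one.

\begin{lemma}\label{lem:patch}
If $\cP_p$ is nonempty for every good $p$, then the characteristic series form a nonempty torsor for a countably infinite product of copies of $\Z[1/M]$.
\end{lemma}

\begin{proof}
Let $L_k$ be the $\Z[1/M]$-span of the forms $\sum\phi(a)E_k(a)$ with $\phi\in\Z[A_N]^\Gamma$. For $k=2$ we require $\sum\phi(a)=0$, and in the real case we put $L_k=0$ for $k$ odd. For $m\ge\max(n,2)$ put $L^m=\prod_{n\le k\le m}L_k$. Let $P_p^m$ be the image of $\cP_p$ in $L^m\otimes\Q_p$.

For each $k\le m$ there is a measure whose $k$th moment is nonzero and whose other moments of orders $0,\dots,m$ vanish. It can be taken even if $k$ is even. Multiplying such measures by the elements $\phi$ shows that $P_p^m$ is a coset of a full $\Z_p$-lattice. If $p>m+1$, the functions $1,x,\dots,x^m$ are independent modulo $p$, so the nonzero moment can be taken to be a unit. If also $p\nmid|\Gamma|$, invariant classes lift to $\Lambda[A_N]^\Gamma$ by averaging. Hence $P_p^m=L^m\otimes\Z_p$ for almost all $p$.

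By the Chinese remainder theorem, the elements of $L^m\otimes\Q$ that lie in every $P_p^m$ form a coset $P^m$ of a $\Z[1/M]$-lattice, with completions $P_p^m$. The map $P^{m+1}\to P^m$ is onto, because it is onto after each completion. By compactness of $\cP_p$, the limit of the $P^m$ is the set of characteristic series. The ranks are unbounded, since $E_k(0)\in L_k$ for even $k\ge\max(n,4)$. The lemma follows.
\end{proof}

For $p\in\{2,3\}$ we have $\Zx=\{\pm1\}\times(1+2p\Z_p)$. Hence $\Lambda[A_N]/(1-\iota)=\Lambda_0[A_N]$, and $D/(1-\iota)$ is the module $\overline D$ of the introduction. From now on, $C_\bullet$ denotes the Koszul complex over $\Lambda_0$ formed with
\[
\partial_\ell[a]=\sum_{\ell^*b=a}[b]-\delta_{\ell^*}[a].
\]
The proof of Lemma \ref{lem:koszul} applies with $\ell^*$ in place of $\ell$. So $C_\bullet$ resolves $\overline D$, and $\overline D$ has a filtration of the same form.

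\begin{proof}[Proof of Theorem \ref{thm:exist}]
Part (2) follows from Lemma \ref{lem:patch}.

(1) Let $n\le2$. If $p\ge5$, there is an even measure $\nu$ of mass $1$ with second moment $0$, and $\nu[0]\in\cP_p$. Now let $p\le3$, so that $x^2\equiv1\pmod p$ on $\Zx$. Every $\mu\in\cP_p$ then has $\deg\mu=-1$, and so $\Gamma$ is $p$-admissible if $\cP_p$ is nonempty.

Conversely, let $\mu\in\overline D^{\,\Gamma}$ have $\deg\mu\ne0$, and put $s=\sum_a\int x^2d\mu_a$. The coefficient of $[0]$ in $\mu-s[0]$ has mass congruent to $-\deg\mu$. So a unit multiple of $\mu-s[0]$ satisfies the first two conditions defining $\cP_p$. If $p=3$, averaging over $a\mapsto\pm a$ gives the third as well.

With Lemma \ref{lem:patch}, this settles $\mathrm{MU}$ and $\mathrm{MSU}$, and also $\mathrm{MSpin}$ when $M$ is even. If $M$ is odd, there is no ring map from $\mathrm{MSpin}$. Indeed, at the prime $2$ the splitting of \cite{ABP} shows that $\mathrm{MSpin}$ is $K(2)$-acyclic, whereas $R_2\ne0$.

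(3) The sum over an orbit of size prime to $p$ is invariant and has nonzero degree. If there is no such orbit, then $\deg$ vanishes on $\Lambda_0[A_N]^\Gamma$. So it suffices to show, in the two stated cases, that $\Lambda_0[A_N]^\Gamma\to\overline D^{\,\Gamma}$ is onto. We use the vanishing of $H^1$ for permutation modules over a torsion-free ring.

Suppose that $\Gamma=\prod\Gamma_\ell$. The invariants of a graded piece of $\overline D$ are $\Lambda_0\otimes\bigotimes J_{\ell^j}^{\Gamma_\ell}$. Each map $\Z[P_{\ell^j}]^{\Gamma_\ell}\to J_{\ell^j}^{\Gamma_\ell}$ is onto, because $H^1(\Gamma_\ell,\Z[P_{\ell^{j-1}}])=0$. The claim follows by induction along the filtration.

Suppose that $N$ has at most two prime factors. The obstruction to lifting an invariant lies in
\[
H^1(\Gamma,C_1/C_2)=\ker\big(H^2(\Gamma,C_2)\to H^2(\Gamma,C_1)\big).
\]
We may assume there are two primes $\ell$ and $\ell'$, since otherwise $C_2=0$. Follow the map $\partial_\ell$ on $C_2=\Lambda_0[A_{N/\ell\ell'}]$ by restriction of functions to $A_{N/\ell\ell'}$. The composite is $U-\delta_{\ell^*}$, where $U$ is an equivariant endomorphism of $\Z_p[A_{N/\ell\ell'}]$. So it suffices to show that $U-\delta_{\ell^*}$ is injective on $H^2(\Gamma,C_2)=\Lambda_0\otimes H$, where $H=H^2(\Gamma,\Z_p[A_{N/\ell\ell'}])$ is finite.

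Filter $H$ by the subgroups $p^iH$. On each graded piece, the determinant of $U-\delta_{\ell^*}$ is, up to sign, a monic polynomial over $\F_p$ evaluated at $\delta_{\ell^*}$. It is nonzero, because $\delta_{\ell^*}$ is a nonconstant element of $\Lambda_0/p\cong\F_p[[T]]$ and is therefore transcendental over $\F_p$.
\end{proof}

\begin{remark}
Wilson \cite{Wil} also states a classification for the Thom spectrum $\mathrm{MSwing}$ of the fiber of $w_4$ on $bspin$. When $M$ is odd there are no such maps to classify. The fiber $K(\Z/2,3)$ of $BSwing\to BSpin$ is $K(2)$-acyclic \cite{RW}, so $\mathrm{MSwing}$ is $K(2)$-acyclic along with $\mathrm{MSpin}$.
\end{remark}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{cor:gamma0}]
Take $M=2N$. If $3\mid N$, there is no condition to check. Otherwise we apply Theorem \ref{thm:exist}(3) to the product group $\Gamma_0(N)$. For each prime $\ell\mid N$ it has an orbit of size $\ell-1$, which is prime to $3$ unless $\ell\equiv1\pmod3$. If every $\ell\mid N$ is $1$ modulo $3$, then $\Gamma_0(N)$ contains a scalar of order $3$ that acts freely on $A_N\setminus0$. In that case every orbit has size divisible by $3$.
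\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Here $M=N=10\ell$. Since $\det\gamma\ne1$, the group $\Gamma$ freely permutes the geometric components of the modular curve of full level $N$. So $\mathscr M_\Gamma$ is a smooth proper curve, and $\pi_{2k-1}R=H^1(\omega^k)=0$ for $k\ge2$. The only remaining obstruction to a complex orientation is $\eta$, which vanishes because $2$ is inverted. By Theorem \ref{thm:exist}, it remains to decide when $\Gamma$ is $3$-admissible.

\emph{Notation.} Put $(\ell_1,\ell_2,\ell_3)=(2,5,\ell)$, so that $(\ell_1^*,\ell_2^*,\ell_3^*)=(-2,-5,\ell)$. Put $y_i=\delta_{\ell_i^*}-1$. Since $-2$ generates $1+3\Z_3$, we have $\Lambda_0=\Z_3[[y_1]]$, and $u_i=y_i/y_1$ lies in $\Lambda_0$. We have $u_1=1$. Since $\ell_1^*\ell_2^*=10\equiv1\pmod9$, the mass of $u_2$ is $-1$ modulo $3$.

We multiply in the group ring $\Lambda_0[A_N]$, and we put $\Nm=1+\gamma+\gamma^2$. The element $\gamma$ acts freely on $A_N\setminus0$. Let $f_j$ be the sum of a set of orbit representatives for $A_{\ell_j}\setminus0$.

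For a scalar $c\in\F_{\ell_j}^\times$, write $c_*f_j-f_j=(\gamma-1)h$ with $h\in\Z[A_{\ell_j}\setminus0]$, and put $\chi_j(c)=\deg h\in\F_3$. This defines a homomorphism $\chi_j$ that is independent of the choices. The maps $\chi_1$ and $\chi_2$ vanish, since their sources have order prime to $3$. To compute $\chi_3$, choose a primitive root $c$ with $c^{(\ell-1)/3}=\gamma$. On each of the $\ell+1$ lines in $A_\ell$, take the representatives $c^iw$ with $0\le i<(\ell-1)/3$. This gives $\chi_3(c)=\ell+1\ne0$. So the kernel of $\chi_3$ is the group of cubes.

\emph{An invariant class.} The sum of the elements of $A_{\ell_i}$ is $1+\Nm f_i$. So for $i\ne j$,
\[
\partial_i1=\Nm f_i-y_i,\qquad
\partial_if_j=(\Nm f_i)f_j-y_if_j+(\gamma-1)h_{ij},
\]
where $\deg h_{ij}=-\ell_i^2\chi_j(\ell_i^*)=-\chi_j(\ell_i^*)$. Moreover
\[
(\Nm f_i)f_j-f_i(\Nm f_j)=\sum_{s=0}^2(\gamma^s-1)(f_i\cdot\gamma^{-s}f_j)=(\gamma-1)b_{ij},
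\]
where $\deg b_{ij}=(0+1+2)\deg f_i\deg f_j=0$. Summing over the permutations $(i,j,k)$ of $(1,2,3)$, define
\[
w_1=\sum\sgn(ijk)\,u_kf_j\,\varepsilon_i\in C_1,\qquad
\xi_1=\sum_{\sgn(ijk)=1}u_k\,\varepsilon_j\wedge\varepsilon_i\in C_2.
\]
Since $u_ky_i$ is symmetric in $i$ and $k$, the terms involving the $y_i$ cancel in $d\xi_1$ and in $dw_1$. We find $d\xi_1=\Nm w_1$ and $dw_1=(\gamma-1)\mu_1$, for an element $\mu_1\in C_0$ with
\[
\deg\mu_1=-\sum\sgn(ijk)\,u_k\chi_j(\ell_i^*)=-\chi_3(\ell_1^*)-\chi_3(\ell_2^*)=-\chi_3(10).
\]
Here $u_k$ stands for its mass modulo $3$. The class of $\mu_1$ in $\overline D$ is invariant. So $\Gamma$ is $3$-admissible if $10$ is not a cube modulo $\ell$.

\emph{The remaining invariant classes.} Suppose that $\mu\in C_0$ represents an invariant class, so $(\gamma-1)\mu=dw$ for some $w$. Then $d\Nm w=0$, so $\Nm w=d\xi$ for some $\xi\in C_2$. In turn, $(\gamma-1)\xi=d\omega$ for some $\omega\in C_3=\Lambda_0$.

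Taking the coefficient of $[0]$ is a $\gamma$-invariant chain map from $C_\bullet$ to the Koszul complex of $(-y_1,-y_2,-y_3)$ over $\Lambda_0$. Applying it to the last equation gives $y_1\omega=0$. So $\omega=0$ and $\xi$ is invariant. Applying it to $d\xi=\Nm w$ shows that the image of $\xi$ is a $2$-cycle modulo $3$.

Over the domain $\Lambda_0/3$, the Koszul differential is $-y_1$ times that of the unimodular sequence $(u_1,u_2,u_3)$. So every $2$-cycle is a multiple of $\xi_1$. An invariant element whose coefficients of $[0]$ are divisible by $3$ is a norm. Hence $\xi=\nu\xi_1+\Nm b$ for some $\nu\in\Lambda_0$ and $b\in C_2$.

It follows that $\Nm(w-\nu w_1-db)=0$. Since $C_1$ is a permutation module, $w-\nu w_1-db=(\gamma-1)w'$ for some $w'$. Then $\mu-\nu\mu_1-dw'$ is an invariant element of $C_0$. It has degree zero, because $\gamma$ acts freely on $A_N\setminus0$. So $\deg\mu$ is a multiple of $\chi_3(10)$, and $\Gamma$ is not $3$-admissible if $10$ is a cube modulo $\ell$.
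\end{proof}

\begin{thebibliography}{ABGHR}

\bibitem[Abs]{Abs} D. Absmeier, \emph{Strictly commutative complex orientations of $Tmf_1(N)$}, arXiv:2108.03079.

\bibitem[ABP]{ABP} D. W. Anderson, E. H. Brown and F. P. Peterson, \emph{The structure of the Spin cobordism ring}, Ann. of Math. 86 (1967).

\bibitem[And]{And} G. W. Anderson, \emph{A double complex for computing the sign-cohomology of the universal ordinary distribution}, Contemp. Math. 224 (1999).

\bibitem[ABGHR]{ABGHR} M. Ando, A. J. Blumberg, D. Gepner, M. J. Hopkins and C. Rezk, \emph{Units of ring spectra, orientations, and Thom spectra via rigid infinite loop space theory}, J. Topol. 7 (2014).

\bibitem[AHR]{AHR} M. Ando, M. J. Hopkins and C. Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.

\bibitem[Beh]{Beh} M. Behrens, \emph{The construction of $tmf$}, in Topological Modular Forms, Math. Surveys Monogr. 201, AMS, 2014.

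\bibitem[DS]{DS} F. Diamond and J. Shurman, \emph{A First Course in Modular Forms}, Springer, 2005.

\bibitem[HL]{HL} M. Hill and T. Lawson, \emph{Topological modular forms with level structure}, Invent. Math. 203 (2016).

\bibitem[Hir]{Hir} F. Hirzebruch, \emph{Elliptic genera of level $N$ for complex manifolds}, in Differential Geometrical Methods in Theoretical Physics, Kluwer, 1988.

\bibitem[Joa]{Joa} M. Joachim, \emph{Higher coherences for equivariant $K$-theory}, in Structured Ring Spectra, Cambridge Univ. Press, 2004.

\bibitem[Kato]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem[Katz]{Katz} N. M. Katz, \emph{Higher congruences between modular forms}, Ann. of Math. 101 (1975).

\bibitem[Kub]{Kub} D. Kubert, \emph{The universal ordinary distribution}, Bull. Soc. Math. France 107 (1979).

\bibitem[Lau]{Lau} G. Laures, \emph{$K(1)$-local topological modular forms}, Invent. Math. 157 (2004).

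\bibitem[MM]{MM} A. Mathew and L. Meier, \emph{Affineness and chromatic homotopy theory}, J. Topol. 8 (2015).

\bibitem[NS]{NS} N. Naumann and J. Sprang, \emph{Simultaneous Kummer congruences and $\mathbb E_\infty$-orientations of KO and tmf}, arXiv:1409.5314.

\bibitem[RW]{RW} D. C. Ravenel and W. S. Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).

\bibitem[Rez]{Rez} C. Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Sen]{Sen} A. Senger, \emph{Obstruction theory and the level $n$ elliptic genus}, arXiv:2203.13743.

\bibitem[Wil]{Wil} D. Wilson, \emph{Orientations and topological modular forms with level structure}, arXiv:1507.05116.

\end{thebibliography}

\end{document}
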